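\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ca}{\mathrm{C}^*}
\newcommand{\ol}[1]{\overline{#1}}

\begin{document}
\title[Boundaries and regular completions]{Boundaries and regular completions of separable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A separable C*-algebra $A$ has two canonical monotone complete extensions: the regular completion $\ol A$ of Wright and Hamana, and the injective envelope $I(A)$, which contains it. We determine when they coincide. The algebra $\ol A$ is injective if and only if $A$ has an essential postliminal ideal. In particular, the regular completion of the CAR algebra is not injective.

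There is a parallel with the idea of Kalantar and Kennedy that an injective envelope is a boundary. The extension $I(A)$ is strongly proximal in a noncommutative sense, while $\ol A$ is extremely proximal, and we construct an element of $I(A)$ that separates these properties. The same element shows that an inclusion with a unique pseudo-expectation need not be aperiodic.

We also classify the regular completions and injective envelopes of separable antiliminal C*-algebras by their centers. In particular, all separable simple non-elementary C*-algebras have the same regular completion and the same injective envelope. We prove that this regular completion is not the generic dynamics factor of Sullivan, Weiss and Wright.
\end{abstract}

\maketitle

\section{Introduction}

A C*-algebra is \emph{monotone complete} if every bounded increasing net of self-adjoint elements has a least upper bound. Von Neumann algebras have this property, and so do injective C*-algebras. Every unital C*-algebra $A$ is contained in a minimal injective C*-algebra, Hamana's injective envelope $I(A)$ \cite{Ham79}. The monotone closure of $A$ in $I(A)$ is its \emph{regular monotone completion} $\ol A$ \cite{Ham81}, so that
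\[
A \subset \ol A \subset I(A).
\]
For separable $A$, the algebra $\ol A$ was first constructed by Wright \cite{Wri76a}, under the name regular $\sigma$-completion. It is the noncommutative analogue of the algebra of bounded Borel functions modulo meager sets.

Wright \cite{Wri76b} proved that if $A$ is unital, simple, separable and infinite dimensional, then $\ol A$ is a factor of type III which is \emph{wild}, meaning that it is not a von Neumann algebra. Two basic questions about these factors have been present since the work of Wright and Hamana. Are they injective? Do they depend on $A$? To our knowledge, the first question was unanswered for every such $A$, including the CAR algebra, and the second was open as well. The monograph of Sait\^o and Wright \cite{SW15} gives a full account of the theory.

In this paper we answer both questions. It is known that $\ol A = I(A)$ when $A$ has an essential postliminal ideal \cite{Ham81,AF08}. Our main result says that among separable C*-algebras this is the only case.

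\begin{thm} \label{main:injective}
Let $A$ be a separable C*-algebra. Then the following are equivalent:
\begin{enumerate}
\item The regular completion $\ol A$ is injective, i.e. $\ol A = I(A)$.
\item The injective envelope $I(A)$ is the monotone closure of a separable C*-subalgebra.
\item The inclusion $A \subset I(A)$ is extremely proximal (Definition \ref{defn:proximal}).
\item The algebra $A$ has an essential postliminal ideal.
\end{enumerate}
\end{thm}

For factors with separable predual, injectivity is equivalent to hyperfiniteness by Connes' theorem \cite{Con76}. Sait\^o and Wright, using results of Hjorth and Kechris, showed that a hyperfinite wild factor need not be injective (see \cite{SW15}). Theorem \ref{main:injective} shows that both implications fail for the envelopes of the CAR algebra $F$. The factor $\ol F$ is hyperfinite but not injective, and the factor $I(F)$ is injective but not even countably generated.

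There is a parallel with the work of Kalantar and Kennedy \cite{KK17}. For a discrete group $G$, they identified the $G$-injective envelope of $\bC$ with the algebra of continuous functions on the Furstenberg boundary. Their key observation is that essentiality of the envelope forces strong proximality of the action. In Proposition \ref{prop:strong} we apply this idea with the algebra $A$ in place of the group. Essentiality implies that for every positive $b \in I(A)$ of norm one, there are $x_1,\dots,x_n \in A$ with
\[
\Big\| \sum_i x_i^* x_i \Big\| = 1 \quad \text{and} \quad \sum_i x_i^*(1-b)x_i \approx 0.
\]
This is strong proximality. For $b \in \ol A$ one can take $n=1$, which is an analogue of extreme proximality. To separate the two envelopes, we prescribe countably many averages of an unknown element $b$, in such a way that no single compression of $b$ can be close to a scalar. We solve any finite number of these conditions in a matrix algebra, and use injectivity to take a mean of the solutions.

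The resulting element has the following property.

\begin{thm} \label{main:states}
Let $A$ be a unital separable antiliminal C*-algebra. There is a positive contraction $b \in I(A)$ such that every state on $A$ has an extension to $\ca(A,b)$ with value $0$ at $b$, and another extension with value $1$ at $b$.
\end{thm}

Kwa\'sniewski and Meyer \cite{KM22} proved that an aperiodic inclusion has a unique pseudo-expectation, and established the converse for large classes of crossed products. Theorem \ref{main:states} implies that the converse is false in general, even for separable inclusions with a faithful pseudo-expectation.

We now turn to the second question. There are $2^{\mathfrak c}$ pairwise non-isomorphic wild factors which embed as operator systems into $B(\ell^2)$ \cite{Ham01,SW15}. We prove that only one of them is the regular completion of a separable C*-algebra.

\begin{thm} \label{main:classification}
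Let $A$ and $B$ be separable antiliminal C*-algebras. Then the following are equivalent:
\begin{enumerate}
\item The regular completions $\ol A$ and $\ol B$ are isomorphic.
\item The injective envelopes $I(A)$ and $I(B)$ are isomorphic.
\item The centers of $\ol A$ and $\ol B$ are isomorphic.
\end{enumerate}
In particular, if $A$ is prime, then $\ol A \cong \ol F$ and $I(A) \cong I(F)$, where $F$ denotes the CAR algebra.
\end{thm}

The closest earlier uniqueness theorem is due to Sullivan, Weiss and Wright \cite{SWW86}. They proved that all free, generically ergodic actions of countable groups on perfect Polish spaces are orbit equivalent modulo meager sets. These actions therefore give rise to a single wild factor, the \emph{generic dynamics factor}. It is hyperfinite, so it is natural to ask whether it is isomorphic to $\ol F$. It is not.

\begin{thm} \label{main:generic}
Let $A$ be a separable antiliminal C*-algebra. There is no normal conditional expectation from $\ol A$ onto a commutative C*-subalgebra. The generic dynamics factor is not isomorphic to the regular completion of any separable C*-algebra.
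\end{thm}

Five sections follow this introduction. Section \ref{sec:prelim} collects the facts we need about monotone complete algebras and their envelopes. In Section \ref{sec:boundaries} we establish the proximality properties of $I(A)$ and $\ol A$. Section \ref{sec:uniqueness} contains the proof of Theorem \ref{main:classification}, and Section \ref{sec:injectivity} contains the proofs of Theorems \ref{main:injective} and \ref{main:states}. In Section \ref{sec:generic} we compare regular completions with the generic dynamics factor.

\section{Preliminaries} \label{sec:prelim}

The envelopes of a non-unital C*-algebra are by definition those of its minimal unitization. Passing to this unitization does not affect whether an algebra is prime, is antiliminal, or has an essential postliminal ideal. From now on, algebras and inclusions are therefore unital. We abbreviate ``unital completely positive'' to ``ucp.''

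\subsection{Monotone complete C*-algebras}

Let $M$ be a monotone complete C*-algebra. If $h$ is the supremum of a bounded increasing net $(h_i)$, then $xhx^*$ is the supremum of $(xh_ix^*)$ for every $x \in M$ \cite{KP70}. The algebra $M$ is an AW*-algebra, so the following facts from \cite{Kap51,Ber72} apply.

The projections in $M$ form a complete lattice, and every projection $p$ has a central cover $c(p)$. Murray--von Neumann equivalence is additive over orthogonal families and satisfies the Schr\"oder--Bernstein theorem. We have $p \vee q - q \precsim p$. If $c(p)c(q) \ne 0$, then $p$ and $q$ have nonzero equivalent subprojections. If $h \in M$ is self-adjoint and $J$ is an open interval meeting its spectrum, then there is a nonzero projection $p$ commuting with $h$ such that the spectrum of $hp$ in $pMp$ lies in the closure of $J$. We call $p$ a spectral projection of $h$.

We say $M$ is \emph{continuous} if it has no nonzero abelian projections. In general, $M$ is the direct sum of an algebra of type I and a continuous algebra. In a continuous algebra, every projection $p$ is the sum of two equivalent projections. By repeated halving, $p$ is the sum of any prescribed finite number of projections with central cover $c(p)$, and it dominates an infinite orthogonal sequence of such projections.

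\begin{lem} \label{lem:scalar}
Let $M$ be a monotone complete C*-algebra, let $q \in M$ be a nonzero projection, let $S \subset M$ be finite and let $\eps>0$. There is a nonzero projection $e \le q$ and there are scalars $\lambda_s$ such that $\|ese - \lambda_s e\| < \eps$ for all $s \in S$.
\end{lem}

\begin{proof}
For one self-adjoint element $s$, take a spectral projection of $qsq$ in $qMq$ for a short interval. The estimate passes to subprojections, so we can treat the real and imaginary parts of the elements of $S$ in turn.
\end{proof}

The next lemma is a standard use of the order limits of Kadison and Pedersen \cite{KP70}.

\begin{lem} \label{lem:columns}
Let $M$ be a monotone complete C*-algebra, and let $(p_n)$ be a sequence of orthogonal projections whose partial sums $P_N$ have supremum $1$.
\begin{enumerate}
\item For $x \in M$, we have $\|x\| = \sup_N \|xP_N\| \le \sum_n \|xp_n\|$.
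\item If $a_n \in M$ and the sums $c_N = \sum_{n \le N} a_np_n$ are bounded, then there is $c \in M$ with $cp_n = a_np_n$ for all $n$.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement holds because $xx^* = \sup_N xP_Nx^*$. For the second, let $0 \le k \le 3$. The sequence
\[
h_N^{(k)} = (c_N + i^kP_N)(c_N + i^kP_N)^* = \sum_{n \le N} (a_n+i^k)p_n(a_n+i^k)^*
\]
is bounded and increasing, and $c_N = \frac14\sum_k i^k h_N^{(k)}$. Let $h^{(k)}$ be its supremum, and put $c = \frac14\sum_k i^k h^{(k)}$.

Fix $n$. Since $xp_n = \frac14 \sum_{l=0}^3 i^l (1+i^lp_n)x(1+i^lp_n)^*$ for all $x$, the sequence $(c_Np_n)_N$ is a linear combination of bounded increasing sequences, and $cp_n$ is the same combination of their suprema. Moreover, $c_Np_n = a_np_n$ for $N \ge n$. If two bounded increasing sequences eventually differ by a constant, then their suprema differ by that constant. Applying this to the real and imaginary parts gives $cp_n = a_np_n$.
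\end{proof}

\subsection{Injective envelopes and regular completions}

The injective envelope $I(A)$ is an injective C*-algebra containing $A$ with the following two properties \cite{Ham79}. It is \emph{essential}: a ucp map on $I(A)$ that is completely isometric on $A$ is completely isometric. It is \emph{rigid}: the only ucp map $I(A) \to I(A)$ that fixes $A$ pointwise is the identity. If $A \subset B \subset I(A)$, then $I(B) = I(A)$. We will often use the fact that a ucp map which is multiplicative on a C*-subalgebra is a bimodule map over that subalgebra.

The algebra $I(A)$ is monotone complete. The self-adjoint part of $\ol A$ is the smallest real subspace of $I(A)$ that contains the self-adjoint part of $A$ and is closed under suprema of bounded increasing nets. We require the following results from \cite{Ham81}. For the third, see also \cite{AF08}.

\begin{thm}[Hamana] \label{thm:hamana}
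Let $A$ be a separable C*-algebra.
\begin{enumerate}
\item The space $\ol A$ is a C*-subalgebra of $I(A)$. Every self-adjoint $b \in \ol A$ is the least upper bound in $\ol A$ of the set $\{a \in A \mid a = a^*,\ a \le b\}$.
\item The algebras $\ol A$ and $I(A)$ have the same center. This center is trivial if and only if $A$ is prime.
\item The algebra $\ol A$ is of type I if and only if $A$ has an essential postliminal ideal, and in this case $\ol A = I(A)$. If $A$ is antiliminal, then $\ol A$ is continuous.
\end{enumerate}
\end{thm}

\section{Envelopes as boundaries} \label{sec:boundaries}

\subsection{Strong proximality}

An action of a discrete group $G$ on a compact space $X$ is minimal and strongly proximal precisely when, for every positive $f \in C(X)$ of norm one, there are convex combinations of translates of $1-f$ with arbitrarily small norm. Extreme proximality \cite{Gla74} is a stronger condition, in which a single group element moves a given proper closed set into a given nonempty open set. This suggests the following terminology.

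\begin{defn} \label{defn:proximal}
An inclusion of C*-algebras $A \subset B$ is \emph{strongly proximal} if for every positive $b \in B$ of norm one and every $\eps>0$, there are $x_1,\dots,x_n \in A$ such that
\[
\Big\|\sum_i x_i^*x_i\Big\| = 1 \quad \text{and} \quad \Big\|\sum_i x_i^*(1-b)x_i\Big\| < \eps.
\]
It is \emph{extremely proximal} if we can always take $n=1$.
\end{defn}

The next result is the counterpart of \cite[Proposition 3.7]{KK17}, and its proof adapts the separation argument given there. It shows that the norm of a positive element of $I(A)$ is always witnessed by finite averages. The element constructed in Section \ref{sec:injectivity} will be specified through its averages.

\begin{prop} \label{prop:strong}
Let $A$ be a C*-algebra. Then the inclusion $A \subset I(A)$ is strongly proximal.
\end{prop}

\begin{proof}
Fix $b$ and $\eps$. For an irreducible representation $\pi$ of $A$ on $H_\pi$, let $K_\pi$ be the set of operators $\Phi(1-b)$, where $\Phi : I(A) \to B(H_\pi)$ is a ucp extension of $\pi$. This set is nonempty, convex and weak* compact. Suppose every $K_\pi$ contains an operator that dominates $\eps/2$. The direct sum of the corresponding maps is completely isometric on $A$, and it decreases the norm of $b$. This contradicts essentiality.

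Hence some $K_\pi$ is disjoint from $\eps/2 + B(H_\pi)_+$. By the Hahn--Banach theorem, there is a normal state $\omega$ with $\sup \omega(K_\pi) < \eps/2$. Fix a unit vector $\xi \in H_\pi$, and let $\phi$ be the corresponding pure state on $A$. After a small perturbation, we may assume that $\omega$ is a finite sum of vector functionals, given by vectors $\pi(a_i)\xi$ with $a_i \in A$. Put $c = \sum_i a_i^*(1-b)a_i$. Compressing the GNS representation shows that every state extension $\psi$ of $\phi$ to $I(A)$ has the form $\langle \Phi(\cdot)\xi,\xi\rangle$ with $\Phi$ as above. Therefore $\psi(c) = \omega(\Phi(1-b)) < \eps/2$.

By \cite{AAP86}, there is a net of positive contractions $e_\lambda \in A$ such that $\phi(e_\lambda)=1$ and $\|e_\lambda(a-\phi(a))e_\lambda\| \to 0$ for all $a \in A$. For any states $\psi_\lambda$ on $I(A)$, every cluster point of the functionals $\psi_\lambda(e_\lambda \cdot e_\lambda)$ has norm at most one and restricts to a multiple of $\phi$. It follows that $\|e_\lambda c e_\lambda\| < \eps$ for some $\lambda$. Put $x_i = a_ie_\lambda$. Then $\phi(\sum_i x_i^*x_i) = 1$, so $\|\sum_i x_i^*x_i\| \ge 1$, and we can rescale.
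\end{proof}

\subsection{Extreme proximality}

\begin{prop} \label{prop:extreme}
Let $A$ be a separable C*-algebra. Then the inclusion $A \subset \ol A$ is extremely proximal.
\end{prop}

\begin{proof}
Let $b \in \ol A$ be positive of norm one, and let $\eps>0$. By Theorem \ref{thm:hamana}, there is a self-adjoint $a \in A$ with $a \le b$ and $a \not\le 1-\eps/2$. Let $x = g(a)$, where $g$ is a continuous function with values in $[0,1]$ that vanishes on $(-\infty,1-\eps/2]$ and equals $1$ at the top of the spectrum of $a$. Then $\|x\|=1$ and $0 \le x(1-b)x \le x(1-a)x \le \eps/2$.
\end{proof}

We will use extreme proximality in the following form.

\begin{defn}
Let $M$ be a monotone complete C*-algebra. A set of nonzero projections in $M$ is a \emph{base} for $M$ if for every nonzero projection $q \in M$ and every $\eps>0$, it contains a projection $p$ with $\|(1-q)p\| < \eps$.
\end{defn}

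\begin{lem} \label{lem:base}
Let $A \subset M$ be an extremely proximal inclusion, where $A$ is separable and $M$ is monotone complete. Then $M$ has a countable base. If $A$ is the closure of an increasing union $A_0$ of finite dimensional C*-subalgebras, then the nonzero projections in $A_0$ form a base.
\end{lem}

\begin{proof}
Let $S$ be a countable dense subset of the unit sphere of $A$. For $x \in S$, choose a spectral projection $p_x$ of $xx^*$ with $xx^*p_x \ge p_x/2$. Then $p_x = xy$ for some $y$ with $\|y\| \le \sqrt2$. Hence $\|(1-q)p_x\| \le \sqrt2\,\|(1-q)x\|$ for every projection $q$. If $q \ne 0$, extreme proximality makes the right side arbitrarily small. In the second case, we can take $S \subset A_0$ and $p_x \in A_0$.
\end{proof}

In particular, $\ol A$ has a countable base whenever $A$ is separable.

Let $(q_n)$ be a base for $M$ and let $z$ be a central projection. If $\|(1-z)q_n\|<1$, then $q_n \le z$, since $(1-z)q_n$ is a projection. It follows that the $q_n$ below $z$ form a base for $Mz$, and that the projections $c(q_n)$ form a base for the center of $M$.

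\subsection{Comparison of projections}

The next result is a form of Wright's theorem that regular completions are of type III \cite{Wri76b}.

\begin{prop} \label{prop:comparison}
Let $M$ be a continuous monotone complete C*-algebra with a countable base. Then every projection in $M$ is equivalent to its central cover.
\end{prop}

\begin{proof}
Let $(q_n)$ be a base, let $e$ be a nonzero projection and put $z = c(e)$. Choose orthogonal projections $e_n \le e$ with central cover $z$. If $q_nz \ne 0$, choose a nonzero projection $p_n \le q_nz$ with $p_n \precsim e_n$. Otherwise put $p_n = 0$.

We claim that $\bigvee_n p_n = z$. If the projection $q = z - \bigvee_n p_n$ is nonzero, then $\|(1-q)q_n\|<1$ for some $n$. Then $q_nz \ne 0$, so $p_n$ is a nonzero subprojection of both $q_n$ and $1-q$. This is a contradiction.

Put $P_0=0$ and $P_n = p_1 \vee \dots \vee p_n$. Then $P_n - P_{n-1} \precsim p_n \precsim e_n$. By additivity $z \precsim e$, and hence $z \sim e$.
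\end{proof}

\section{Uniqueness} \label{sec:uniqueness}

\subsection{A copy of the CAR algebra}

In this section we find a copy of the CAR algebra which, together with the center, provides a base. The construction is in the spirit of Glimm's \cite{Gli61}. Here Proposition \ref{prop:comparison} allows us to obtain exact, unital systems of matrix units.

\begin{lem} \label{lem:step}
Let $M$ be a continuous monotone complete C*-algebra with a countable base. Let $F_0 \subset M$ be a unital copy of $M_d$, let $q \in M$ be a nonzero projection and let $\eps>0$. There is a copy $F_1 \supset F_0$ of $M_{dk}$ in $M$, where $k \ge 2$ is a power of two, such that
\[
\|(1-q)pz\| < \eps
\]
for some nonzero projection $p \in F_1$ and some nonzero central projection $z \in M$.
\end{lem}

\begin{proof}
Let $(e_{ij})$ be matrix units for $F_0$, and let $N$ be the relative commutant of $F_0$. Then $M = F_0 \otimes N$ and $N \cong e_{11}Me_{11}$. So $N$ is continuous and monotone complete, and it has the same center as $M$. By Proposition \ref{prop:comparison}, projections in $N$ with the same central cover are equivalent in $N$. The same proposition gives $x \in M$ with $xx^* = q$ and $x^*x = e_{11}c(q)$. Write $x = \sum_i e_{i1}x_i$ with $x_i \in N$, so that $\sum_i x_i^*x_i = c(q)$.

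By Lemma \ref{lem:scalar}, there is a decreasing sequence of nonzero projections $f_m \le c(q)$ in $N$ such that each $f_mx_i^*x_jf_m$ is within $1/m$ of a multiple of $f_m$. Let $\omega$ be a state on $N$ with $\omega(f_m)=1$ for all $m$, and let $V$ be the span of $x_1,\dots,x_d$. Then
\begin{equation} \label{eqn:gram}
\lim_m \|f_m y^*y' f_m - \omega(y^*y')f_m\| = 0, \quad y,y' \in V.
\end{equation}
Choose $y_1,\dots,y_r \in V$ with $\omega(y_i^*y_j) = \delta_{ij}$ that span $V$ modulo the null space of this form. Write $x_i = \sum_j \gamma_{ij}y_j + u_i$ with $\omega(u_i^*u_i)=0$. Then $\sum_{i,j}|\gamma_{ij}|^2 = \omega(c(q)) = 1$.

Let $f = f_m$ for large $m$, and let $Y$ be the row $(y_1f,\dots,y_rf)$. By (\ref{eqn:gram}), each $u_if$ is small and $Y^*Y$ is close to the unit of $M_r(fNf)$. The entries $v_1,\dots,v_r$ of $Y(Y^*Y)^{-1/2}$ satisfy $v_i^*v_j = \delta_{ij}f$, and $v_j$ is close to $y_jf$. Hence for $m$ large enough, the element
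\[
w = \sum_{i,j} \gamma_{ij}\, e_{i1}v_j
\]
satisfies $\|w - xf\|<\eps$. Since $qx = x$, we have $\|(1-q)w\| < \eps$.

Put $z = c(f)$. We now replace $f$ by one half $f'$ of it, and replace $v_j$ and $w$ by $v_jf'$ and $wf'$. The estimate for $w$ is preserved, and the projection $z - \sum_j v_jv_j^*$ now has central cover $z$. Let $k>r$ be a power of two, and split this projection into $k-r$ projections in $N$ with central cover $z$. Each of them is equivalent to $f$. We obtain $v_1,\dots,v_k \in N$ with $v_i^*v_j = \delta_{ij}f$ and $\sum_j v_jv_j^* = z$.

The elements $v_iv_j^*$ are matrix units in $Nz$. If $z \ne 1$, add to them a unital system of $k \times k$ matrix units in $N(1-z)$. This gives a unital copy of $M_k$ in $N$, and we put $F_1 = F_0 \otimes M_k$. Let $p \in F_1$ be the rank one projection onto the unit vector $(\gamma_{ij}) \in \bC^d \otimes \bC^k$. Then $ww^* = pz$, and so $\|(1-q)pz\| = \|(1-q)w\| < \eps$.
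\end{proof}

\begin{prop} \label{prop:car}
Let $M$ be a continuous monotone complete C*-algebra with a countable base, and let $\mathcal Z$ be a countable base for its center. There is an increasing sequence of unital matrix subalgebras $F_n \subset M$ generating a copy of the CAR algebra, and a countable set $\mathcal R$ of nonzero projections in $\bigcup_n F_n$, such that
\[
\{rz \mid r \in \mathcal R,\ z \in \mathcal Z\}
\]
is a base for $M$.
\end{prop}

\begin{proof}
Let $(q_n)$ be a base in which every member is repeated infinitely often. Starting from $\bC$, apply Lemma \ref{lem:step} recursively to obtain algebras $F_n$, nonzero projections $r_n \in F_n$ and nonzero central projections $z_n$ with $\|(1-q_n)r_nz_n\| < 1/n$. By shrinking $z_n$, we may assume that $z_n \in \mathcal Z$. Let $\mathcal R$ consist of the $r_n$. Each $r_n$ has central cover $1$, so all the products $rz$ are nonzero. They form a base because
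\[
\|(1-q)r_nz_n\| \le \|(1-q)q_n\| + 1/n
\]
for every projection $q$. Finally, the sizes of the $F_n$ are powers of two that tend to infinity, so their union is dense in a copy of the CAR algebra.
\end{proof}

\subsection{Rigidity}

Throughout this section, $C$ is the closure of an increasing union $C_0$ of a sequence of finite dimensional C*-algebras. We call a monotone complete C*-algebra $M \supset C$ a \emph{completion} of $C$ if the nonzero projections in $C_0$ form a base for $M$. By Proposition \ref{prop:extreme} and Lemma \ref{lem:base}, the algebra $\ol C$ is a completion of $C$. We will prove that there is no other.

We need a simple perturbation. Let $p,r \in C_0$ be projections with $p \ne 0$ and $\|(1-r)p\| \le 1/2$. Then $prp \ge \frac34 p$, so $w = rp(prp)^{-1/2}$ is a partial isometry in $C_0$. Write $r[p] = ww^*$. This is a nonzero subprojection of $r$, and for every projection $q \le r$ in an algebra containing $C$,
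\begin{equation} \label{eqn:perturb}
\|(1-q)\,r[p]\| = \|r(1-q)p(prp)^{-1/2}\| \le 2\|(1-q)p\|.
\end{equation}

\begin{lem} \label{lem:local}
Let $M$ be a completion of $C$, let $b \in M$, let $r \in C_0$ be a nonzero projection and let $\eps>0$. There is a nonzero projection $p \le r$ in $C_0$ and an element $a \in C_0$ such that $\|(b-a)p\| < \eps$.
\end{lem}

\begin{proof}
We may assume that $\|b\| \le 1$. By Lemma \ref{lem:scalar}, the compression of $b$ to some nonzero projection below $r$ is as close to a scalar as we wish. Using the base and (\ref{eqn:perturb}), we obtain a nonzero projection $e \le r$ in $C_0$ and a scalar $\lambda$ with $\|ebe - \lambda e\| < \eps/2$.

It remains to approximate $y = (1-e)be$, which we do by approximating its graph. Let $q$ be the range projection of $e+y$. It is nonzero, and $(1-e-y)q=0$ because $(1-e-y)(e+y)=0$. Fix $0<\delta < \min(1/4,\eps/64)$, and choose a nonzero projection $p' \in C_0$ with $\|(1-q)p'\|<\delta$. Then
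\begin{equation} \label{eqn:graph}
\|(1-e)p' - yep'\| \le 2\delta.
\end{equation}
Put $s = \|ep'\|$. Then $1 \le s + \|(1-e)p'\| \le 2s+2\delta$, so $s \ge 1/4$.

Let $p \in C_0$ be the eigenprojection of $ep'e$ for the eigenvalue $s^2$. Then $0 \ne p \le e$ and $ep'p = s^2p$. Multiplying (\ref{eqn:graph}) on the right by $s^{-2}p$ gives $\|s^{-2}(1-e)p'p - yp\| \le 32\delta$. Since $bp = ebep + yp$, we can take $a = \lambda + s^{-2}(1-e)p'$.
\end{proof}

The errors in Lemma \ref{lem:local} can be made summable over a partition of unity.

\begin{lem} \label{lem:partition}
Let $M$ be a completion of $C$, let $b \in M$ and let $\eps>0$. There are orthogonal projections $p_n \in C_0$ and elements $a_n \in C_0$ such that
\[
\sum_n \|(b-a_n)p_n\| \le \eps,
\]
and such that the partial sums of $\sum_n p_n$ have supremum $1$ in every completion of $C$.
\end{lem}

\begin{proof}
Let $(q_n)_{n \ge 1}$ be a norm dense sequence in the set of nonzero projections of $C_0$. It is a base for every completion. Suppose $p_1,\dots,p_{n-1}$ have been chosen, and put $r_n = 1 - \sum_{j<n}p_j$. If $\|(1-r_n)q_n\| < 1/4$, use Lemma \ref{lem:local} to choose a nonzero projection $p_n \le r_n[q_n]$ and $a_n \in C_0$ with $\|(b-a_n)p_n\| < 2^{-n}\eps$. Otherwise put $p_n = a_n = 0$.

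Suppose that in some completion, the projection $q = 1 - \sup_N \sum_{n \le N} p_n$ is nonzero. Choose $n$ with $\|(1-q)q_n\|<1/4$. Since $q \le r_n$, the first case occurred at stage $n$, and (\ref{eqn:perturb}) gives $\|(1-q)\,r_n[q_n]\| \le 1/2$. But $p_n$ is a nonzero subprojection of both $r_n[q_n]$ and $1-q$. This is a contradiction.
\end{proof}

\begin{thm} \label{thm:rigidity}
Let $M$ be a completion of $C$. Then the identity map on $C$ extends to a *-isomorphism from $M$ onto $\ol C$.
\end{thm}

\begin{proof}
By injectivity, the identity map on $C$ extends to a ucp map $\theta : M \to I(C)$, which is a $C$-bimodule map.

Fix $b \in M$ and $\eps>0$, and take $p_n$ and $a_n$ from Lemma \ref{lem:partition}. Put $P_N = \sum_{n \le N}p_n$ and $c_N = \sum_{n \le N}a_np_n$. The sequence $(P_N)$ has supremum $1$ in $M$ and in $\ol C$, and hence in $I(C)$. Applying $\theta$ gives $\sum_n \|(\theta(b)-a_n)p_n\| \le \eps$. Thus
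\[
\|bP_N - c_N\| \le \eps \quad \text{and} \quad \|\theta(b)P_N - c_N\| \le \eps.
\]
By Lemma \ref{lem:columns}(1), $\|b\| \le \|\theta(b)\| + 2\eps$. By Lemma \ref{lem:columns}(2), there is $c \in \ol C$ with $cp_n = a_np_n$ for all $n$, and then $\|\theta(b)-c\| \le \eps$. Since $\eps$ was arbitrary, $\theta$ is an isometry from $M$ into $\ol C$.

Next fix $c \in \ol C$ and $\eps>0$, and apply Lemma \ref{lem:partition} to $c$ in the completion $\ol C$. With the resulting $p_n$ and $a_n$, Lemma \ref{lem:columns} gives $b \in M$ with $bp_n = a_np_n$ for all $n$, and $\|\theta(b)-c\| \le \eps$. Hence the range of $\theta$ is all of $\ol C$.

Finally, let $u \in \ol C$ be unitary and put $b = \theta^{-1}(u)$. Then $\|b\|=1$, so $1 = \theta(b)^*\theta(b) \le \theta(b^*b) \le 1$, and similarly for $bb^*$. Thus $b$ belongs to the multiplicative domain of $\theta$. These elements span $M$, so $\theta$ is a *-isomorphism.
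\end{proof}

\subsection{Classification}

\begin{thm} \label{thm:classification}
Let $M_1$ and $M_2$ be continuous monotone complete C*-algebras with countable bases. If their centers are isomorphic, then $M_1 \cong M_2$.
\end{thm}

\begin{proof}
Identify the two centers, and let $\mathcal Z$ be a countable base for the center. Let $D$ be the unital C*-algebra generated by $\mathcal Z$. For $i=1,2$, Proposition \ref{prop:car} gives a copy of the CAR algebra $F$ in $M_i$. Together with $D$, it generates a copy of $D \otimes F$. This is an AF algebra, and $M_i$ is a completion of it. By Theorem \ref{thm:rigidity}, both $M_1$ and $M_2$ are isomorphic to $\ol{D \otimes F}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:classification}]
(1) $\Rightarrow$ (2) This holds because $I(A) = I(\ol A)$ and $I(B) = I(\ol B)$.

(2) $\Rightarrow$ (3) This follows from Theorem \ref{thm:hamana}(2).

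(3) $\Rightarrow$ (1) The algebras $\ol A$ and $\ol B$ are continuous by Theorem \ref{thm:hamana}(3), and they have countable bases by Proposition \ref{prop:extreme} and Lemma \ref{lem:base}. Hence Theorem \ref{thm:classification} applies.

If $A$ is prime, then the centers of $\ol A$ and $\ol F$ are both trivial, which gives the last statement.
\end{proof}

\begin{cor}
Let $G$ be a countably infinite group with the infinite conjugacy class property. Then $I(\ca_r(G)) \cong I(F)$, where $F$ denotes the CAR algebra.
\end{cor}

\begin{proof}
The algebra $\ca_r(G)$ has a faithful factor representation of type $\mathrm{II}_1$, so it is prime and antiliminal.
\end{proof}

Thus the injective envelope which contains the crossed product of the Furstenberg boundary in \cite{KK17} is the same for all of these groups.

\section{Injectivity} \label{sec:injectivity}

\subsection{Prescribed averages} \label{sec:averages}

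Let $F_1 \subset F_2 \subset \cdots$ be unital inclusions of matrix algebras. Write
\[
F_m = B(H_m), \quad d_m = \dim H_m, \quad H_{m+1} = H_m \otimes \bC^{k_m},
\]
and assume that $k_m \ge m d_m$. For each $m$, fix a number $t_m \in \{0,1\}$ and a unit vector $\eta_m \in H_m$. Let $p_m \in F_m$ be the projection onto $\bC\eta_m$, and put $f^{(m)}_{ij} = p_m \otimes e_{ij} \in F_{m+1}$, where $(e_{ij})$ are matrix units for $M_{k_m}$. On any C*-algebra containing $F_{m+1}$, define
\[
\Theta_m(x) = \frac1{k_m}\sum_{i,j=1}^{k_m} f^{(m)}_{ij}\, x\, f^{(m)}_{ji}.
\]
This is a completely positive contraction with $\Theta_m(1) = p_m$. We consider the conditions
\begin{equation} \label{eqn:conditions}
\|\Theta_m(x)-t_mp_m\| \le 1/m.
\end{equation}

The projections $p_m$ are arbitrary, so these conditions may appear to conflict. For instance, we could have $p_n \le p_m$ and $t_n \ne t_m$. The next lemma shows that they are nevertheless compatible. The induction works because we also prescribe the solution on one arbitrary vector.

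\begin{lem} \label{lem:finite}
Let $n \ge 1$, let $\zeta \in H_n$ and let $t \in \{0,1\}$. There is a projection $T \in F_n$ such that $T\zeta = t\zeta$ and $T$ satisfies (\ref{eqn:conditions}) for all $m<n$.
\end{lem}

\begin{proof}
For $n=1$ take $T = t1$. Suppose the statement holds for $n$, and let $\zeta \in H_n \otimes \bC^{k_n}$. By the Schmidt decomposition, there is an orthonormal basis $u_1,\dots,u_{k_n}$ of $\bC^{k_n}$ such that
\[
\zeta = \sum_{l \le d_n} \zeta_l \otimes u_l, \quad \zeta_l \in H_n.
\]
By the induction hypothesis, there are projections $T_1,\dots,T_{k_n} \in F_n$ satisfying (\ref{eqn:conditions}) for all $m<n$, with
\[
T_l\zeta_l = t\zeta_l \ \text{ for } l \le d_n, \qquad T_l\eta_n = t_n\eta_n \ \text{ for } l > d_n.
\]
Let $g_l$ be the projection onto $\bC u_l$, and put $T = \sum_l T_l \otimes g_l$. This is a projection in $F_{n+1}$, and $T\zeta = t\zeta$.

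For $m<n$, the elements $f^{(m)}_{ij}$ and $p_m$ belong to $F_n$. Hence
\[
\Theta_m(T) - t_mp_m = \sum_l (\Theta_m(T_l) - t_mp_m) \otimes g_l,
\]
which has norm at most $1/m$. For $m=n$, we have
\[
\Theta_n(T) = \Big(\frac1{k_n}\sum_l \langle T_l\eta_n,\eta_n\rangle\Big)p_n.
\]
All the terms of the sum lie in $[0,1]$, and all but at most $d_n$ of them are equal to $t_n$. Therefore $\|\Theta_n(T)-t_np_n\| \le d_n/k_n \le 1/n$.
\end{proof}

\subsection{Separating the envelopes}

\begin{thm} \label{thm:element}
Let $M$ be a continuous monotone complete C*-algebra with a countable base, and let $I$ be an injective C*-algebra containing $M$. There is a positive contraction $b \in I$ such that
\[
\|qbq\| = \|q(1-b)q\| = 1
\]
for every nonzero projection $q \in M$. In particular, $b \notin M$, and $M$ is not injective.
\end{thm}

\begin{proof}
Take $(F_n)$, $\mathcal R$ and $\mathcal Z$ as in Proposition \ref{prop:car}. Let $(r_m,t_m)$ be a sequence in $\mathcal R \times \{0,1\}$ in which every pair occurs infinitely often. After passing to a subsequence of $(F_n)$, we may assume that $r_m \in F_m$ and $k_m \ge md_m$, in the notation of Section \ref{sec:averages}. Choose $\eta_m$ in the range of $r_m$, so that $p_m \le r_m$.

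By Lemma \ref{lem:finite}, there are projections $T_n \in F_n$ that satisfy (\ref{eqn:conditions}) for $m<n$. Let $T$ be the image of the sequence $(T_n)$ in $\ell^\infty(M)/c_0(M)$, and identify $M$ with the constant sequences in this algebra. Then $T$ satisfies (\ref{eqn:conditions}) for every $m$. Since $I$ is injective, the inclusion of $M$ extends to a ucp map
\[
\Lambda : \ell^\infty(M)/c_0(M) \to I.
\]
This is an $M$-bimodule map, so it commutes with each $\Theta_m$. Hence the positive contraction $b = \Lambda(T)$ also satisfies (\ref{eqn:conditions}) for every $m$.

Let $r \in \mathcal R$ and $z \in \mathcal Z$. If $r_m = r$, then $\Theta_m(rz\,x\,rz) = z\Theta_m(x)z$ for all $x \in I$, and $\|p_mz\|=1$. If in addition $t_m=1$, then
\[
\|rz\,b\,rz\| \ge \|z\Theta_m(b)z\| \ge 1-1/m.
\]
If instead $t_m=0$, the same estimate holds for $1-b$. Both cases occur for infinitely many $m$, so $\|b^{1/2}rz\| = \|(1-b)^{1/2}rz\| = 1$.

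Now let $q \in M$ be a nonzero projection. For $x = b^{1/2}$ and for $x = (1-b)^{1/2}$,
\[
1 = \|x\,rz\| \le \|xq\| + \|(1-q)rz\|.
\]
The projections $rz$ form a base, so $\|xq\|=1$. This proves the first statement.

No compression $qbq$ is within distance less than $1/2$ of a multiple of $q$, so $b \notin M$ by Lemma \ref{lem:scalar}. If $M$ were injective, we could take $I=M$, which gives a contradiction.
\end{proof}

\begin{rem}
The commutative model for this construction is a system of constraints along the orbits of a group action which can be solved on each orbit, but has no solution with the Baire property. The graph $G_0$ of Kechris, Solecki and Todorcevic \cite{KST99} is the basic example. In the present setting, the value of a solution has to be controlled on every vector, and not only on the vectors of a fixed basis. The Schmidt decomposition in Lemma \ref{lem:finite} provides this control.
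\end{rem}

\begin{proof}[Proof of Theorem \ref{main:injective}]
(4) $\Rightarrow$ (1) This is part of Theorem \ref{thm:hamana}(3).

(1) $\Rightarrow$ (2) and (1) $\Rightarrow$ (3) The first implication is trivial, and the second is Proposition \ref{prop:extreme}.

(2) $\Rightarrow$ (4) and (3) $\Rightarrow$ (4) We first observe that either hypothesis gives a countable base for $I(A)$. For (3), this is Lemma \ref{lem:base}. For (2), we may assume that $I(A)$ is the monotone closure of a separable C*-algebra $B$ containing $A$. Then $I(A) = I(B) = \ol B$, so Proposition \ref{prop:extreme} and Lemma \ref{lem:base} apply to $B$.

A nonzero continuous summand of $I(A)$ would be injective and would have a countable base. This is impossible by Theorem \ref{thm:element}. Hence $I(A)$ is of type I.

Suppose that $\ol Az$ is continuous for some nonzero central projection $z \in \ol A$. By Theorem \ref{thm:hamana}(2), $z$ is central in $I(A)$, so it dominates a nonzero abelian projection of $I(A)$. The closed ideal $J \subset I(A)z$ generated by this projection is liminal. By essentiality, the quotient map $I(A) \to I(A)/J$ is not injective on $\ol A$. Thus $J \cap \ol A$ is a nonzero liminal ideal of $\ol Az$. It contains a nonzero commutative hereditary subalgebra, and hence a nonzero abelian projection of $\ol Az$. This is a contradiction. Therefore $\ol A$ is of type I, and (4) follows from Theorem \ref{thm:hamana}(3).
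\end{proof}

The next result follows from Proposition \ref{prop:strong} and Theorem \ref{main:injective}.

\begin{cor}
Let $A$ be a separable antiliminal C*-algebra. Then $\ol A$ is not injective, and the inclusion $A \subset I(A)$ is strongly proximal but not extremely proximal.
\end{cor}

\subsection{Extensions of states}

\begin{proof}[Proof of Theorem \ref{main:states}]
Apply Theorem \ref{thm:element} to $\ol A \subset I(A)$ to obtain $b$. Fix $t \in \{0,1\}$, and let $K$ be the set of restrictions to $A$ of the states $\psi$ on $I(A)$ with $\psi(b)=t$. This set is convex and weak* compact.

Let $a \in A$ be self-adjoint, let $\lambda$ be the top of its spectrum and let $\eps>0$. There is a spectral projection $q \in \ol A$ of $a$ with $qaq \ge (\lambda-\eps)q$. Since $qbq$ and $q(1-b)q$ have norm one, there is a state $\psi$ on $I(A)$ with $\psi(q)=1$ and $\psi(b)=t$. Then $\psi(a) \ge \lambda-\eps$. Hence $\sup_{\phi \in K}\phi(a) = \lambda$, and by the Hahn--Banach theorem, $K$ contains every state on $A$.
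\end{proof}

A \emph{pseudo-expectation} for an inclusion $A \subset B$ is a ucp map $B \to I(A)$ that extends the identity on $A$ \cite{PZ15}. The inclusion has the \emph{almost extension property} if the pure states on $A$ with a unique state extension to $B$ are weak* dense among the pure states \cite{NR14}. For separable $B$, this property is equivalent to aperiodicity of the inclusion \cite{KM22}.

\begin{cor}
Let $A$ be a unital separable antiliminal C*-algebra. There is a separable C*-algebra $B \supset A$ such that the inclusion has a unique pseudo-expectation, which is faithful, but the inclusion is not aperiodic.
\end{cor}

\begin{proof}
Let $B = \ca(A,b) \subset I(A)$ be as in Theorem \ref{main:states}. Every pseudo-expectation extends to a ucp map on $I(A)$, so by rigidity it is the inclusion map. No state on $A$ extends uniquely to $B$, so the almost extension property fails.
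\end{proof}

\section{The generic dynamics factor} \label{sec:generic}

The generic dynamics factor is the monotone complete crossed product of the algebra of bounded Borel functions modulo meager sets by a countable group. We need only two of its properties: it is a factor of type III, and it has a normal conditional expectation onto this commutative subalgebra \cite{SWW86,SW15}. Here a positive map is \emph{normal} if it preserves suprema of bounded increasing nets.

\begin{lem} \label{lem:spread}
Let $M$ be a continuous monotone complete C*-algebra, and let $E$ be a conditional expectation from $M$ onto a unital commutative C*-subalgebra $D$. For every nonzero projection $q \in M$ and every $\eps>0$, there is a positive contraction $x \in M$ with $\|E(x)\| \le \eps$ and $\|qxq\| \ge 1/2$.
\end{lem}

\begin{proof}
Let $n \ge 2/\eps$ be a power of two. By halving, there is a nonzero projection $e$ and there are $v_1,\dots,v_n \in M$ with $v_i^*v_j = \delta_{ij}e$ and $\sum_i v_iv_i^* = q$. Fix a state $\omega$ with $\omega(e)=1$. Put $v = n^{-1/2}\sum_i \zeta_iv_i$, where the $\zeta_i$ are independent and uniformly distributed on the unit circle. The mean of $\omega(v^*E(vv^*)v)$ is
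\[
\frac1{n^2}\Big( \sum_{i,j}\omega\big(v_i^*E(v_jv_j^*)v_i\big) + \sum_{i,j}\omega\big(v_i^*E(v_iv_j^*)v_j\big) - \sum_i \omega\big(v_i^*E(v_iv_i^*)v_i\big) \Big).
\]
The first sum is at most $n$, and the third is nonnegative. The matrix $[E(v_iv_j^*)]$ is positive, and its trace is $E(q) \le 1$. Since $D$ is commutative, this matrix has norm at most one. Hence the second sum is also at most $n$.

We can therefore choose the $\zeta_i$ so that the projection $p = vv^* \le q$ and the state $\psi = \omega(v^* \cdot v)$ satisfy $\psi(p)=1$ and $\psi(E(p)) \le 2/n \le \eps$. Put
\[
d = (1+E(p)/\eps)^{-1/2} \in D, \qquad x = dpd.
\]
Then $E(x) = E(p)(1+E(p)/\eps)^{-1} \le \eps$. By Jensen's inequality,
\[
\|qxq\| \ge \|pdp\|^2 \ge \psi(d)^2 \ge \big(1+\psi(E(p))/\eps\big)^{-1} \ge 1/2. \qedhere
\]
\end{proof}

\begin{thm} \label{thm:no-expectation}
Let $M$ be a continuous monotone complete C*-algebra with a countable base. Then there is no normal conditional expectation from $M$ onto a unital commutative C*-subalgebra.
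\end{thm}

\begin{proof}
Suppose that $E$ is such an expectation. Let $(q_n)_{n \ge 1}$ be a base and put $\gamma = 1/20$. By Lemma \ref{lem:spread}, there are positive contractions $x_n$ with $\|E(x_n)\| \le 2^{-n}\gamma$ and $\|q_nx_nq_n\| \ge 1/2$.

The function $g(s) = s/(1+s)$ is operator monotone on $[0,\infty)$. Hence the positive contractions $h_N = g(x_1+\dots+x_N)$ increase to a positive contraction $h$. Since $h_N \le x_1+\dots+x_N$, normality gives $E(h) \le \gamma$. On the other hand, $h \ge g(x_n) \ge x_n/2$, and so $\|q_nhq_n\| \ge 1/4$ for every $n$.

Since $E(h) \le \gamma$, the spectrum of $h$ meets $[0,\gamma]$. Thus there is a nonzero projection $q$ with $\|hq\| \le 2\gamma$. Choosing $n$ with $\|(1-q)q_n\|<\gamma$ gives $\|hq_n\| \le 3\gamma < 1/4$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:generic}]
The regular completion of a separable C*-algebra has a countable base, and it is continuous if the algebra is antiliminal. The first statement therefore follows from Theorem \ref{thm:no-expectation}. The same theorem shows that the generic dynamics factor has no countable base, which gives the second statement.
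\end{proof}

\end{document}
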